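\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\pr}{\operatorname{pr}}

\title{On the entropy dissipation in degenerate non-linear anisotropic parabolic equations}
\author{Claude}
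\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
An entropy solution of $u_t+\div_x(\varphi(u)-a(u)\nabla_xu)=0$ dissipates entropy at least at the rate prescribed by the diffusion. We study the excess dissipation of arbitrary bounded solutions, for coefficients that are smooth of finite type (for instance, real analytic) and satisfy the nonlinearity-diffusivity condition. Let $K$ be the common kernel of the matrices $a(u)$. In every dimension, all entropy solutions satisfy the entropy \emph{equality} if and only if $K=\{0\}$, even when each $a(u)$ has rank one. For any $K$ the excess is carried by a set of codimension at least one. If $\dim K\le4$, it is concentrated on a rectifiable set of shocks and is given by the jump formula. This covers all such equations with nonzero diffusion in up to five space variables.

\medskip
Keywords: degenerate parabolic equations, entropy solutions, entropy equality, kinetic defect measure, shock waves, rectifiability
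\end{abstract}

\section{Introduction}

We study the equation
\begin{equation}\label{eq}
u_t+\div_x(\varphi(u)-a(u)\nabla_xu)=0
\end{equation}
in an open subset $\Omega$ of the half-space $\Pi=(0,+\infty)\times\R^n$. For the moment the flux $\varphi$ is only continuous, and $a=b^\top b$ with a locally bounded Borel matrix $b(u)$, whose rows we denote by $b_j(u)$. The matrix $a(u)$ may be singular for every $u$. Let $A$ be a primitive of $a$. For $\eta\in C^2(\R)$ put $\varphi_\eta(u)=\int_0^u\eta'\,d\varphi$ and $A_\eta(u)=\int_0^u\eta'\,dA$. We use the notion of solution due to Chen and Perthame \cite{CP}. Our results are local, so we impose no initial condition.

\begin{definition}\label{def}
A function $u\in L^\infty(\Omega)$ is an entropy solution (e.s.) of (\ref{eq}) if

(i) $g_j\doteq\div_x\int_0^ub_j(v)dv\in L^2_{loc}(\Omega)$, $j=1,\ldots,n$;

(ii) $\div_x\int_0^u\psi(v)b_j(v)dv=\psi(u)g_j$ for all $\psi\in C^1(\R)$ and all $j$;

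(iii) for every convex $\eta\in C^2(\R)$, with $g=(g_1,\ldots,g_n)$,
\begin{equation}\label{entr}
\mu_\eta\doteq\eta(u)_t+\div_x\varphi_\eta(u)-D_x^2\cdot A_\eta(u)+\eta''(u)|g|^2\le0\quad\mbox{in }\D'(\Omega).
\end{equation}
\end{definition}

Well-posedness of the Cauchy problem was proved in \cite{CP} for locally Lipschitz flux. For continuous flux, Panov \cite{Pa} constructed the largest and the smallest e.s. and proved comparison and decay theorems. These results use only the sign of $\mu_\eta$. Our aim is to compute this measure. It vanishes for smooth solutions, and a shock wave contributes a surface measure to it. The question is whether shocks are its only source.

For conservation laws ($a\equiv0$) this is the concentration problem of De Lellis, Otto and Westdickenberg \cite{DOW}, who proved that the shock set is rectifiable. The answer is positive for $BV$ solutions, by Vol'pert's chain rule \cite{Vol}, and in one space variable \cite{DR,BM}. Silvestre \cite{Sil} proved that no entropy is dissipated outside the closure of the shock set. The multidimensional problem is listed as open in \cite{AMT}; its analogue for the planar eikonal equation is settled in the preprint \cite{TWW}. For isotropic diffusion, Carrillo \cite{Car} obtained entropy equalities at the levels where the diffusion does not degenerate, using functions of $A(u)$ as test functions. This requires control of a full gradient, which is missing when $a(u)$ is singular. We know of no earlier identification of $\mu_\eta$ for bounded solutions with such anisotropic diffusion.

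We assume that the essential range of $u$ is a compact subset of an open interval $O$ on which the following two conditions hold.

\medskip
(R) The functions $\varphi$ and $a$ are of class $C^\infty$, and no nonzero element of the linear span $\V$ of the functions $1,\varphi_i',a_{ij}$ has a zero of infinite order.

(ND) There is no $\xi\ne0$ such that $\xi\cdot\varphi$ is affine and $a\xi\equiv0$.
\medskip

Real analytic coefficients satisfy (R), and (ND) is the usual nonlinearity-diffusivity condition. The space of \emph{inviscid directions} is
$$
K=\{\xi\in\R^n:\ a(v)\xi=0\ \mbox{ for all }v\in O\}.
$$
Our main results are the following four theorems. The first three assume (R) and (ND).

\begin{theorem}\label{th1}
The entropy equality $\mu_\eta=0$ holds for all e.s. and all $\eta\in C^2(\R)$ if and only if $K=\{0\}$.
\end{theorem}

If $K\ne\{0\}$, the equation has planar shock waves. So an equation without planar shock waves has no anomalous dissipation of any kind. There is no restriction on the dimension or on the rank of $a(u)$. For instance, the theorem applies to any analytic flux with the rank one diffusion $a_{ij}(u)=u^{i+j-2}$. It also applies to the streamline diffusion $a=\varphi'\otimes\varphi'$ when the $\varphi_i'$ are analytic and linearly independent.

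\begin{theorem}\label{th2}
For any $K$ and any e.s., the measures $\mu_\eta$ are concentrated on a subset of $\Omega\subset\R^{n+1}$ of Hausdorff dimension at most $n$.
\end{theorem}

Write $z=(t,x)$ and $\Phi(v)=(v,\varphi(v))$. Let $P$ be the orthogonal projection of $\R^{n+1}$ onto $\R\times K$, and $P'$ the complementary projection. The natural dilations for (\ref{eq}) are
$$
T_r=rP+\sqrt r\,P'.
$$
We call $z$ a \emph{shock point} if there are numbers $u_-<u_+$ and a unit vector $\nn\in\R\times K$ such that, as $r\to0$, the functions $y\mapsto u(z+T_ry)$ converge in $L^1_{loc}$ to the function equal to $u_\pm$ for $\pm\nn\cdot y>0$. At such a point we write $[F]=F(u_+)-F(u_-)$.

\begin{theorem}\label{th3}
Let $\dim K\le4$. For every e.s. there is a countably $n$-rectifiable set $S$ of shock points, on which $\nn\cdot[\Phi]=0$, such that for all $\eta\in C^2(\R)$
\begin{equation}\label{jump}
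\eta(u)_t+\div_x\varphi_\eta(u)-D_x^2\cdot A_\eta(u)=-\eta''(u)|g|^2+\nn\cdot([\eta],[\varphi_\eta])\,\Hn|_S.
\end{equation}
\end{theorem}

The hypothesis holds if $a(v)$ has rank at least $n-4$ for a single $v\in O$, and in particular if $n\le5$ and $a\not\equiv0$. The theorems also allow $a\equiv0$, although our subject is the equation with diffusion. We do not prove (\ref{jump}) for $\dim K\ge5$.

The last theorem covers strongly degenerate equations and the continuous fluxes with power singularities that motivate \cite{Pa}. It does not require (ND).

\begin{theorem}\label{th4}
Let $\varphi$ be continuous and $a$ locally bounded. Suppose there is an open subset of $\R$ of full measure on each component $O$ of which (R) holds and $\dim K\le4$. Then the measures $\mu_\eta$ vanish on the set of points where the e.s. $u$ is essentially continuous.
\end{theorem}

Conditions (R) and (ND) cannot simply be dropped from the first three theorems.

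\begin{example}
Let $n=1$, $\varphi=0$, and $a=b=\one_{\R\setminus F}$, where $F$ is a nowhere dense compact set of positive measure. Then $A$ is strictly increasing, and $u=A^{-1}(x)$ is a continuous e.s. in any bounded domain, with $g=1$. Here $-\mu_\eta$ is the image of $\eta''(v)\one_F(v)\,dt\,dv$ under the map $x=A(v)$. So the entropy equality fails although $K=\{0\}$.

Next let $n=2$, $a=0$, $\varphi=(u^2/2,0)$, and $u=-\sgn(x_1-\ell(x_2))$, where $\ell$ is continuous and nowhere approximately differentiable. Condition (ND) fails. The dissipation is a multiple of the image of $dt\,dx_2$ on the graph $x_1=\ell(x_2)$, and it gives no mass to rectifiable surfaces.
\end{example}

The proofs start from the identity that Perthame \cite{Per} and Chen and Perthame \cite{CP} used for uniqueness. We apply it with arbitrary renormalizations, and with kernels adapted to short intervals of values. These kernels are a parabolic version of the two-parameter scaling in \cite{Sil}. The identity shows that a large density of excess dissipation forces $u$ almost to omit an interval of values. It also shows that $u$ takes values on both sides of this gap at much smaller scales, and this forces a larger density there. Alternating the two steps, we find that the gap shrinks more slowly than any power of the scale. When $K=\{0\}$, the diffusion excludes such gaps. When $\dim K\le4$, a count of double zeros shows that the gap cannot close, and a blow-up argument modelled on \cite{DOW} finishes the proof.

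\section{Preliminaries}

Put $N=n+1$. We extend $a$ and $b$ by zeros in the time direction, and $\nabla$, $D^2$ refer to $z\in\R^N$. Let $\chi_v=\one_{\{u>v\}}$ and
$$
q_v=-((u-v)^+)_t-\div_x\bigl(\chi_v(\varphi(u)-\varphi(v))\bigr)+D_x^2\cdot\bigl(\chi_v(A(u)-A(v))\bigr).
$$
By (iii), the $q_v$ are nonnegative measures on $\Omega$, locally bounded uniformly in $v$. They vanish unless $v$ lies between the essential bounds of $u$. On $\Omega\times\R$ define
$$
q=q_v\,dv,\qquad\nu=\delta_{u(z)}(dv)\,dz,\qquad\pi=|g|^2\nu,\qquad m=q-\pi.
$$
Then $\mu_\eta=-\int\eta''(v)\,m(\cdot,dv)$, so that $m\ge0$. We denote by $\bar q$, $\bar m$ the projections of $q$, $m$ to $\Omega$. Until Section~\ref{last} we assume (R) and (ND). We have the kinetic formulation of \cite{CP}:
\begin{equation}\label{kin}
L_v\chi_v\doteq\Phi'(v)\cdot\nabla\chi_v-a(v)\cdot D^2\chi_v=\partial_vq,
\end{equation}
\begin{equation}\label{chain}
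\int\psi(v)b(v)\nabla\chi_v\,dv=\psi(u)g.
\end{equation}
By a monotone class argument, (\ref{chain}) holds for all bounded Borel $\psi$.

Fix a compact interval $\I\subset O$ containing the range of $u$ in its interior. It suffices to work with points $z$ in a fixed open set $\Omega_0\Subset\Omega$. The scale $r$ is always small, and the positive constants $c,C$ do not depend on the scales.

\begin{lemma}\label{remez}
There is $k\ge1$ such that for all $p\in\V$, all intervals $J\subset\I$ and all sets $F\subset J$ of positive measure,
$$
\sup_J|p|+|J|\sup_J|p'|\le C(|J|/|F|)^k\sup_F|p|.
$$
\end{lemma}

\begin{proof}
Fix a norm on $\V$. By (R) and compactness there is $k\ge1$ with $\max_{i\le k}|p^{(i)}|\ge c\|p\|$ on $\I$. Let $h=|J|$, and let $\tilde p$ be $p$ rescaled from $J$ to $[0,1]$. Then $\|\tilde p\|_{C^k}\ge ch^k\|p\|$, and so $\|\tilde p^{(k+1)}\|_\infty\le Ch\|\tilde p\|_{C^k}$. Choose $k+1$ points of $F$ at mutual distances at least $c|F|$. Lagrange interpolation at these points and Rolle's theorem give
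$$
\|\tilde p\|_{C^k}\le C(h/|F|)^k\sup_F|p|+C\|\tilde p^{(k+1)}\|_\infty.
$$
For small $h$ the last term is absorbed. A longer $J$ is divided into equal pieces of length comparable to a small constant, and the estimate on the piece where $F$ is densest bounds $\|p\|$.
\end{proof}

For an interval $J\subset\I$ of length $h$ define
$$
T_{r,J}=\Bigl(\frac1h\int_J\bigl(r^2\Phi'\otimes\Phi'+ra\bigr)dv\Bigr)^{1/2},\qquad E_{r,J}=T_{r,J}B_1,
$$
where $B_1$ is the open unit ball. The matrix is positive definite by (R) and (ND). By (ND), $|T_{r,\I}\zeta|$ is comparable to $|T_r\zeta|$. For $J=\I$ we therefore replace $T_{r,\I}$ by $T_r$, and write $E_r=T_rB_1$.

Apply Lemma~\ref{remez} to the functions $\Phi'\cdot\zeta$ and $a\zeta\cdot\zeta$. If $r'\le r$ and $J'\subset J$ has length $h'$, we obtain
\begin{equation}\label{incl}
c\,\frac{r'}{r}\Bigl(\frac{h'}{h}\Bigr)^kE_{r,J}\subset E_{r',J'}\subset C\sqrt{\frac{r'}{r}}\,E_{r,J}.
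\end{equation}
Moreover, with $T=T_{r,J}$, the normalized coefficients $V=rT^{-1}\Phi'$ and $\tilde a=rT^{-1}aT^{-1}$ satisfy
\begin{equation}\label{norm}
|V|+h|V'|+|\tilde a|\le C\ \mbox{ on }J,\qquad\frac1h\int_{J_0}(V\otimes V+\tilde a)dv\ge c\,\mathrm{Id},
\end{equation}
where $J_0$ is the middle half of $J$. For $J=\I$ we have $V=P\Phi'+\sqrt rP'\Phi'$ and $\tilde a=a$.

\begin{lemma}\label{cover}
For finite nonnegative measures $\lambda,\mu$ on $\R^N$ and $\gamma>0$,
$$
\mu\{z:\ \lambda(z+E_r)>\gamma\mu(z+E_r)\mbox{ for some }r>0\}\le C\lambda(\R^N)/\gamma.
$$
Consequently the Lebesgue--Besicovitch differentiation theorem holds for the sets $z+E_r$.
\end{lemma}

\begin{proof}
By monotone convergence it is enough to treat bounded sets and finitely many values of $r$. Select ellipsoids in order of decreasing $r$, each centered outside those already selected, until the set is covered. We need to bound their overlap.

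Suppose that two selected ellipsoids $z_i+E_{r_i}$, $i=1,2$, contain the origin, the first being selected earlier. Put $y_i=T_{r_i}^{-1}z_i\in B_1$ and $\epsilon=r_2/r_1\le1$. If $P'y_1\cdot P'y_2\ge0$, then
$$
1\le|y_1-\epsilon Py_2-\sqrt\epsilon P'y_2|^2\le(1-\epsilon)|y_1|^2+\epsilon|y_1-y_2|^2,
$$
so $|y_1-y_2|\ge1$. In orthonormal coordinates adapted to $P$, each orthant therefore contains a bounded number of the points $y_i$.
\end{proof}

Fix an even probability density $\rho\in C^2$ which is positive exactly on $B_1$, is a nonincreasing function of $\|y\|=\inf\{r:y\in E_r\}$, and satisfies $|\nabla\rho|+|D^2\rho|\le C\rho^{3/4}$. One may take it constant near the origin and proportional to $((1-\|y\|)^+)^8$ near $\partial B_1$. Given $(r,J)$, a hat denotes convolution in $z$ with $\rho(T^{-1}z)/\det T$. Thus $\hat\nu(z,\cdot)$ is a probability measure, while $\hat q,\hat m,\hat\pi$ are functions of $(z,v)$. We also put
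$$
f=\hat\chi,\qquad X=T\nabla f,\qquad Y=T(D^2f)T.
$$
Then $\partial_vf=-\hat\nu$. By (\ref{kin}) and H\"older's inequality, at each $z$,
\begin{equation}\label{dq}
r\partial_v\hat q=V\cdot X-\tilde a\cdot Y,\qquad|X|+|Y|\le C,
\end{equation}
\begin{equation}\label{XY}
|X(w)-X(w')|+|Y(w)-Y(w')|\le C\hat\nu((w,w'])^{3/4},\qquad w<w'.
\end{equation}
In particular, $r\hat q$ is $C$-Lipschitz on $J$. For $J=\I$ it vanishes at the endpoints, and hence is bounded. It follows that for each fixed $\Lambda$,
\begin{equation}\label{upper}
q_w(z+\Lambda E_r)\le C_\Lambda|E_r|/r\quad\mbox{for all }w.
\end{equation}

The next lemma says that passing across a gap in the values of $u$ costs dissipation. We write $\langle F\rangle_B=|F\cap B|/|B|$.

\begin{lemma}\label{poinc}
Let $B=z+2E_{r,J}$ and $w\in J$. Then
$$
\langle u>w\rangle_B\,\langle u\le w\rangle_B\le C\Bigl(\frac{r\,q(B\times J)}{h^2|B|}+\langle u\in J\rangle_B\Bigr)^{1/2}.
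$$
\end{lemma}

\begin{proof}
Let $\epsilon$ be the expression in parentheses. We may assume $\epsilon\le1$. Pass to the variables $y\in B_2$, writing points of $B$ as $z+Ty$. Equation (\ref{kin}) becomes
$$
V\cdot\nabla\chi_v=\div(\tilde a\nabla\chi_v)+r\partial_vq,
$$
with $q$ transformed as a density. If $|\psi_1|\le Ch^{-1}\one_J$, then by (\ref{chain}) and (\ref{norm}) the field $\int\psi_1\tilde a\nabla\chi_v\,dv$ is bounded by $Ch^{-1}\sqrt r|g|\one_J(u)$. Its norm in $L^2(B_2)$ is at most $C\sqrt\epsilon$, since $\pi\le q$.

Take a smooth $\psi$ supported inside $J$, with $0\le\psi\le1/h$, $\psi=1/h$ on $J_0$, and $|\psi'|\le C/h^2$. Multiplying the equation by $\psi V$ and integrating in $v$, we find
$$
\int\psi(V\otimes V+\tilde a)\nabla\chi_v\,dv=\div F+\lambda,\qquad\|F\|_{L^2(B_2)}+|\lambda|(B_2)\le C\sqrt\epsilon,
$$
where $F$ is a matrix field and $\lambda$ is a vector measure. For $v\in J$ we have $|\chi_v-\chi_w|\le\one_J(u)$. So we may replace $\chi_v$ by $\chi_w$ on the left, changing $F$ by at most $C\sqrt\epsilon$ in $L^2$. By (\ref{norm}), $\nabla\chi_w$ itself then has a representation of this form.

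By Bogovskii's theorem \cite[Theorem III.3.1]{Gal}, a bounded function with zero mean on a ball is the divergence of a field in $W_0^{1,2N}$ with controlled norm. This field is controlled in $C^0$ and in $W^{1,2}$. Test the representation of $\nabla\chi_w$ with the field corresponding to $\chi_w-\langle u>w\rangle_B$. The result follows.
\end{proof}

\begin{corollary}\label{reg}
Let $s=1/(4k+8)$ and $u_r(y)=u(z+T_ry)$. Uniformly in $z$ and $r$,
$$
\int_{B_1}|u_r(y+y_0)-u_r(y)|dy\le C|y_0|^{2s},\qquad|y_0|\le1.
$$
\end{corollary}

\begin{proof}
Divide $\I$ into intervals $J$ of small length $h$, and put $r'=h^2r$. By (\ref{incl}), $ch^{k+2}E_r\subset E_{r',J}\subset ChE_r$. Apply Lemma~\ref{poinc} to $z'+2E_{r',J}$, where $J\ni w$, and average over $z'\in z+2E_r$ and $w\in\I$. Both terms in parentheses have mean at most $Ch$, the first by (\ref{upper}). So the left side has mean at most $C\sqrt h$. For $|y_0|\le ch^{k+2}$, this left side controls the mean of $|\chi_w(\cdot+T_ry_0)-\chi_w|$ over $z'+E_{r',J}$. The integral in the statement is therefore at most $C\sqrt h$.
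\end{proof}

\begin{proposition}\label{renorm}
Given $(r,J)$, define for each $z$ a measure in the variable $v$ by
$$
e(z,dv)=\hat q\,\hat\nu(dv)-(a\nabla f\cdot\nabla f)\,dv.
$$
Then
\begin{equation}\label{CS}
e\ge0,\qquad\hat m\,(a\nabla f\cdot\nabla f)\,dv\le\hat q\,e.
\end{equation}
For every $\Omega_1\Subset\Omega$ and $0<\delta<1/8$,
\begin{equation}\label{esmall}
\int_{\Omega_1}e(z,\I)dz\le Cr^s,
\end{equation}
\begin{equation}\label{twosided}
\int_{\Omega_1}\int_J\hat q\,\one_{\{f\notin(\delta,1-\delta)\}}\,dv\,dz\le Ch(\delta+r^s/\delta).
\end{equation}
\end{proposition}

\begin{proof}
Let $\hat\nu_0$ be the density of the absolutely continuous part of $\hat\nu(z,\cdot)$. By (\ref{chain}), $b\nabla f\,dv$ is the convolution of $g\nu$. The Cauchy--Schwarz inequality on shrinking intervals gives $a\nabla f\cdot\nabla f\le\hat\pi\hat\nu_0$ for a.e. $v$. Hence $e\ge\hat m\hat\nu_0\,dv$, and (\ref{CS}) follows since $\hat\pi\le\hat q$.

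Let $\Psi\in C^2([0,1])$ with $\Psi(0)=\Psi(1)=0$. From $L_vf=\partial_v\hat q$ and $\partial_vf=-\hat\nu$ we obtain
\begin{equation}\label{id}
L_v\Psi(f)=\partial_v\bigl(\Psi'(f)\hat q\bigr)+\Psi''(f)\,e.
\end{equation}
At a jump of $f(z,\cdot)$, the factor $\Psi''(f)$ means the average of $\Psi''$ over the jump. Let $\phi\in C_0^\infty(\Omega)$ be nonnegative and equal to $1$ on $\Omega_1$. The integral $\int f(1-f)dv$ is an average of increments of $u$ over distances at most $C\sqrt r$. Corollary~\ref{reg}, used at a fixed scale, gives
$$
\int_{\operatorname{supp}\phi}\int f(1-f)\,dv\,dz\le Cr^s.
$$
Testing (\ref{id}) with $\phi$, for $\Psi(f)=f(1-f)$, we get (\ref{esmall}).

For general $\Psi$ we have $|\Psi(f)|\le\|\Psi''\|_\infty f(1-f)$. Test (\ref{id}) with $\phi(z)\psi(v)$, where $\psi'=\one_J$ and $0\le\psi\le h$. This gives
$$
\Bigl|\int\!\!\int_J\phi\,\Psi'(f)\hat q\,dv\,dz\Bigr|\le Chr^s\|\Psi''\|_\infty.
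$$
Choose $\Psi'=\omega-\int_0^1\omega$, where $0\le\omega\le1$, $|\omega'|\le C/\delta$, $\omega=1$ outside $(\delta,1-\delta)$, and $\omega=0$ on $[2\delta,1-2\delta]$. Since $\int\!\int_J\phi\hat q\le Ch$, we obtain (\ref{twosided}).
\end{proof}

\section{Main results}

In this section $r$ runs over the numbers $r_j=2^{-j}$, and $J$ runs over the half-open dyadic subintervals of $\I$ of length $h\ge r^2$. For each $(r,J)$, tile $\R^N$ by the images $R$ under $T_{r,J}$ of a grid of cubes of diameter $1/4$. Let $R^*$ be the concentric dilate of $R$ by a large fixed factor. By (\ref{incl}) we can choose it to contain $R+2E_{r,J}$, and also every tile for $(r,J')$, $J'\subset J$, that meets $R$.

Given $(z,v)$, $r$ and $h$, let $R\times J$ be the cell containing $(z,v)$, and put
$$
\theta(r,h)=\frac{r\,m(R\times J)}{h^2|R|},\qquad\Theta(r,h)=\frac{r\,q(R^*\times J)}{h^2|R|}.
$$

\begin{lemma}\label{typ}
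For $m$-a.e. $(z,v)\in\Omega_0\times\I$ and every rational $\kappa\in(0,s/(40k))$, the following properties hold for all sufficiently small $r$ and all admissible lengths $h\le h_1$:

(a) $\theta(r,h)\ge r^{1+\kappa}/h$;

(b) $h\,\theta(r,h)\ge r^\kappa h_1\Theta(r,h_1)$;

(c) $h\int_{R^*}e(z',J)dz'\le r^{s/2}m(R\times J)$;

(d) $r^\kappa<f<1-r^\kappa$ at some point of $R\times J$.
\end{lemma}

\begin{proof}
Fix $r,h,h_1$. The cells violating (a) have total $m$-measure at most $Cr^\kappa$. For (b), fix a cell $R_1\times J_1$ with $|J_1|=h_1$. Its exceptional points lie in cells contained in $R_1^*\times J_1$ on which $m$ has mean density less than $r^\kappa q(R_1^*\times J_1)/(h_1|R_1|)$. Their measure is at most $Cr^\kappa q(R_1^*\times J_1)$, and these bounds sum to at most $Cr^\kappa$.

By (\ref{esmall}), applied to each of the $C/h$ intervals $J$, the cells violating (c) have measure at most $Cr^{s/2}$. Finally, $m(R\times J)\le C\int_{R\times J}\hat q$. So by (\ref{twosided}) the cells violating (d) have measure at most $C(r^\kappa+r^{s-\kappa})$. There are $O(j^2)$ pairs $(h,h_1)$ at the scale $r_j$, and the Borel--Cantelli lemma applies.
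\end{proof}

We call such points \emph{typical}, and fix one of them. Given $\kappa$, we say that $(r,h)$ is \emph{heavy} if $\theta(r,h)\ge r^{-(k+1)\kappa}$.

\begin{lemma}\label{gap}
If $r$ is small and $(r,h)$ is heavy, then
$$
\hat q(z,v)\ge ch/r,\qquad\langle u\in J\rangle_{z+\frac14E_{r,J}}\le Cr^{s/4}.
$$
\end{lemma}

\begin{proof}
Put $\theta=\theta(r,h)$ and $\lambda=\theta h/r=m(R\times J)/(h|R|)$. At any $z'\in R$, the mean of $\hat m$ over $J$ is at least $c\lambda$. By (b), the mean of $\hat q$ is at most $Cr^{-\kappa}\lambda$. By (\ref{dq}), the oscillation of $\hat q$ on $J$ is at most $Ch/r=C\lambda/\theta$. Hence
\begin{equation}\label{qb}
c\lambda\le\hat q(z',\cdot)\le Cr^{-\kappa}\lambda\quad\mbox{on }J,
\end{equation}
which proves the first claim.

By (c) we can choose $z'\in R$ with $e(z',J)\le r^{s/2}\lambda$. We work at this point, and put
$$
\gamma=\hat\nu(J),\qquad d(w)=r\,a\nabla f\cdot\nabla f=\tilde a(w)X(w)\cdot X(w).
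$$
Since $\hat m\le\hat q$, (\ref{qb}) shows that $\hat m\ge c\lambda$ on a subset of $J$ of measure at least $cr^\kappa h$. By (\ref{CS}), the integral of $d$ over this subset is at most $Cr^{1-\kappa}e(J)\le Cr^{s/2-\kappa}\theta h$. Thus $d\le Cr^{s/2-2\kappa}\theta$ on a set $F\subset J$ with $|F|\ge cr^\kappa h$.

By (\ref{XY}), $X$ varies on $J$ by at most $C\gamma^{3/4}$. Lemma~\ref{remez}, applied to $w\mapsto\tilde a(w)X(v)\cdot X(v)$, now yields
$$
\sup_Jd\le Cr^{-k\kappa}\bigl(r^{s/2-2\kappa}\theta+\gamma^{3/2}\bigr).
$$
The definition of $e$ and (\ref{qb}) give $c\lambda\gamma\le e(J)+(h/r)\sup_Jd$. Therefore
$$
\gamma\le Cr^{s/2-(k+2)\kappa}+Cr^{-k\kappa}\theta^{-1}\gamma^{3/2}.
$$
The last term is at most $Cr^\kappa\gamma$ and can be absorbed. So $\gamma\le r^{s/4}$. It remains to note that $z+\frac14E_{r,J}\subset z'+\frac12E_{r,J}$, and that $\rho\ge c$ on $\frac12B_1$.
\end{proof}

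For the kernel corresponding to $(r_j,\I)$ we write
$$
Q_j(w)=r_j\hat q(z,w),\qquad\nu_j=\hat\nu(z,\cdot).
$$
The functions $Q_j$ are uniformly bounded and uniformly Lipschitz, and $\nu_{j+1}\le C\nu_j$. The notation $x_j\ge r_j^{o(1)}$ means that for every $\varepsilon>0$ we have $x_j\ge r_j^\varepsilon$ for all large $j$.

\begin{lemma}\label{iter}
At a typical point, $Q_j(v)\ge r_j^{o(1)}$. Moreover, for large $j$ there are intervals $J_j\ni v$ with $|J_j|\ge r_j^{o(1)}$ and $\nu_j(J_j)\le r_j^{s/5}$.
\end{lemma}

\begin{proof}
Put $\epsilon_0=s/(8N)$. Let $(r,h)$ be heavy and $r^{1+\epsilon_0}\le r'\le c_0r$, with $c_0$ small. By (\ref{incl}), the set $B=z+2E_{r',J}$ lies in $z+\frac14E_{r,J}$ and fills a fraction at least $c(r'/r)^N$ of it. Lemma~\ref{gap} gives $\langle u\in J\rangle_B\le Cr^{s/8}$.

By (d) at the scale $r'$, there is $w\in J$ for which both $\langle u>w\rangle_B$ and $\langle u\le w\rangle_B$ are at least $c(r')^\kappa$. Since $r^{s/8}=o((r')^{2\kappa})$, Lemma~\ref{poinc} implies $\Theta(r',h)\ge c(r')^{2\kappa}$. By (b),
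\begin{equation}\label{step}
(r',h')\mbox{ is heavy whenever }(r')^2\le h'\le(r')^{(k+5)\kappa}h.
\end{equation}

Let $0<\varepsilon<1/2$. Choose an integer $l$ with $2(1+\epsilon_0/2)^{-l}<\varepsilon/2$, and then $\kappa$ with $l(k+5)\kappa<\varepsilon/2$. Given a small $r$, take dyadic scales $r^{(i)}$ comparable to $r^{(1+\epsilon_0/2)^{i-l}}$, $0\le i\le l$, with $r^{(l)}=r$. By (a), the pair $(r^{(0)},h^{(0)})$ is heavy for $h^{(0)}$ comparable to $(r^{(0)})^{3/2}$. Apply (\ref{step}) $l$ times, taking the largest allowed length each time. The restriction $h'\ge(r')^2$ holds throughout, since $l(k+5)\kappa<1/2$. We conclude that for every small $r$ there is a heavy pair $(r,h)$ with $h\ge r^\varepsilon$.

For a suitable fixed $i$, the ellipsoid $E_{r_j,J}$ lies in $\frac12E_{r_{j-i}}$ and fills a fraction at least $ch^{kN}$ of it. So Lemma~\ref{gap} gives $Q_{j-i}(v)\ge ch^{1+kN}$. Next, if $r_j$ is comparable to $r^{1+3k\varepsilon}$, then $E_{r_j}\subset\frac14E_{r,J}$ by (\ref{incl}), and Lemma~\ref{gap} gives $\nu_j(J)\le Cr^{s/4-3kN\varepsilon}$. As $\varepsilon$ is arbitrarily small, both claims follow.
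\end{proof}

We now determine the shape of $Q_j$ across the gap. Put $\tau=s/(5N)$, $\sigma=\tau/10$, and
$$
\W=\{\,c_1+\zeta\cdot\Phi:\ c_1\in\R,\ \zeta\in\R\times K\,\}.
$$
For large $j$, let $I_j$ be the component of $\{Q_j>r_j^\sigma\}$ that contains $v$. By Lemma~\ref{iter} and the Lipschitz bound,
\begin{equation}\label{far}
\dist(v,\partial I_j)\ge r_j^{o(1)}.
\end{equation}

\begin{proposition}\label{profile}
At a typical point, $\nu_j(I_j)\to0$. There is a bounded sequence $p_j\in\W$ with $p_j(v)=Q_j(v)$ such that, for each fixed $i\ge0$ and all large $j$,
\begin{equation}\label{prof}
|Q_{j+i}-p_{j+i}|\le r_j^\sigma\quad\mbox{on }I_j.
\end{equation}
\end{proposition}

\begin{proof}
Let $r=r_j$, use the kernel for $(r,\I)$, and let $z'\in z+r^\tau E_r$. By (\ref{upper}) and the smoothness of $\rho$, the function $r\hat q(z',\cdot)$ differs from $Q_j$ by at most $Cr^\tau$. Likewise, $\hat\nu(z',\cdot)$ differs from $\nu_j$ by at most $Cr^\tau$ in total variation. In particular, $\hat\nu(z',J_j)\le Cr^\tau$.

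By (\ref{chain}), $\int_{J_j}a\nabla\chi_w\,dw=\one_{J_j}(u)b(u)^\top g$. Convolve this identity with the kernel and with its first derivatives. The mean of $r|g|^2$ over $z'+E_r$ is bounded, by (\ref{upper}). So the Cauchy--Schwarz inequality gives, at $z'$,
$$
\Bigl|\int_{J_j}aX\,dw\Bigr|+\Bigl|\int_{J_j}aY\,dw\Bigr|\le C\hat\nu(J_j)^{1/2}.
$$
By Lemma~\ref{remez}, $\int_{J_j}a\,dw\ge c|J_j|^{k+1}P'$. Together with (\ref{XY}) this yields
\begin{equation}\label{flat}
|P'X(v)|+|P'Y(v)|\le C|J_j|^{-k-1}r^{\tau/2}\le r^{\tau/3}.
\end{equation}

By (c) and (\ref{upper}), we can choose $z'\in z+r^\tau E_r$ with $re(z',\I)\le Cr^{s/2-N\tau}\le r^\tau$. For $w\in I_j$, let $\gamma(w)$ be the $\hat\nu(z',\cdot)$-measure of the closed interval between $v$ and $w$. Since $r\hat q(z',\cdot)\ge r^\sigma/2$ on $I_j$, the definition of $e$, (\ref{XY}) and (\ref{flat}) give
$$
\gamma(w)\le Cr^{-\sigma}\Bigl(r^{2\tau/3}+\Bigl|\int_v^w\gamma(w')^{3/2}dw'\Bigr|\Bigr).
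$$
The right side is continuous in $w$, and it is $o(r^{\tau/2})$ as long as $\gamma\le r^{\tau/2}$ strictly between $v$ and $w$. Hence $\gamma\le r^{\tau/2}$ on all of $I_j$. It follows that $\nu_{j+i}(I_j)\le C_ir^{\tau/2}$ for each $i\ge0$.

Finally, at the point $z$ put
$$
p_j(w)=Q_j(v)+PX(v)\cdot(\Phi(w)-\Phi(v)).
$$
Formulas (\ref{dq}), (\ref{XY}) and (\ref{flat}), used at the scale $r_{j+i}$, show that $|Q_{j+i}'-p_{j+i}'|\le C_ir^{\tau/3}$ a.e. on $I_j$. This proves (\ref{prof}).
\end{proof}

\subsection{Proof of Theorem~\ref{th1}}

Let $K=\{0\}$. Then $\W$ consists of affine functions. At a typical point, (\ref{prof}) gives $p_j\le2r_j^\sigma$ at both ends of $I_j$. Hence $Q_j(v)=p_j(v)\le2r_j^\sigma$, which contradicts Lemma~\ref{iter}. So there are no typical points, and $m=0$.

Conversely, let $0\ne\xi\in K$. By (ND), $\xi\cdot\varphi$ is strictly convex or strictly concave on some subinterval of $O$. Take an admissible shock wave $U$ of $U_t+(\xi\cdot\varphi(U))_y=0$ with values in this subinterval. Since $b\xi\equiv0$, the function $U(t,\xi\cdot x)$ is an e.s. of (\ref{eq}) with $g=0$. If its front meets $\Omega$, then $\mu_\eta\ne0$ for $\eta(u)=u^2$. \qed

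\begin{corollary}
Let $K=\{0\}$. Suppose that uniformly bounded classical solutions $u^\varepsilon$ of (\ref{eq}), with $a$ replaced by $a+\varepsilon\,\mathrm{Id}$, converge in $L^1_{loc}$ to an e.s. $u$. Then $\sqrt\varepsilon\nabla_xu^\varepsilon\to0$ and $b(u^\varepsilon)\nabla_xu^\varepsilon\to g$ strongly in $L^2_{loc}$.
\end{corollary}

\begin{proof}
The entropy equalities for $u^\varepsilon$ and for $u$, with $\eta(u)=u^2/2$, show that $\varepsilon|\nabla_xu^\varepsilon|^2+|b(u^\varepsilon)\nabla_xu^\varepsilon|^2\to|g|^2$ in $\D'$. Since $b(u^\varepsilon)\nabla_xu^\varepsilon\rightharpoonup g$, both claims follow.
\end{proof}

\subsection{Proof of Theorem~\ref{th2}}

By Lemma~\ref{iter} and the Lipschitz bound, $\int Q_j\,dw\ge r_j^{o(1)}$ at every typical point. So $\bar m|_{\Omega_0}$ is concentrated on the set $Z$ of points where $r_j\bar q(z+E_{r_j})/|E_{r_j}|\ge r_j^{o(1)}$.

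Fix $\varepsilon>0$ and $j_0$, and consider the points at which this quantity is at least $r_j^\varepsilon$ for all $j\ge j_0$. For $r=r_j$, $j\ge j_0$, a disjoint family of sets $z+E_r$ centered at such points has at most $Cr^{1-\varepsilon}/|E_r|$ members. If the family is maximal, the sets $z+2E_r$ cover all these points. Each of them is covered by $C|E_r|r^{-N}$ balls of radius $r$, so $Cr^{-n-\varepsilon}$ balls suffice. Taking the union over $j_0$, we get $\dim Z\le n+\varepsilon$ for every $\varepsilon>0$. \qed

\section{The concentration property}

From now on $\dim K\le4$, so that $\dim\W\le6$.

\subsection{Auxiliary lemmas}

The next lemma is the only source of the restriction on $\dim K$.

\begin{lemma}\label{nodes}
Every $v\in\I$ outside a finite set has a neighborhood such that, for all distinct $w_1,\ldots,w_6$ in it and all $p\in\W$,
$$
|p(v)|\le C\sum_{i=1}^6|p(w_i)|\prod_{l\ne i}|w_i-w_l|^{-1}.
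$$
\end{lemma}

\begin{proof}
By (R), at any point the space $\W$ has a basis with distinct finite orders of vanishing. So its Wronskian has only zeros of finite order, and finitely many of them lie in $\I$. At any other point $v$ we have $\sum_{i=0}^5|p^{(i)}(v)|\ge c\|p\|$. If the nodes are close to $v$, the same lower bound holds for the sum of the moduli of the divided differences $p[w_1,\ldots,w_i]$, $1\le i\le6$. Their explicit formula gives the claim, since we may assume that all distances between nodes are less than one.
\end{proof}

We next show that small values of $Q_j$ persist at all finer scales. Put $\delta_j=r_j^{\sigma/2}$. Fix $i_0$ so large that the tile $R\ni z$ for $(r_{j+i_0},\I)$ always satisfies $R^*\subset z+\frac12E_{r_j}$. Set $\widetilde Q_j(w)=r_jq_w(R^*)/|R|$, so that
\begin{equation}\label{sand}
cQ_{j+i_0}\le\widetilde Q_j\le CQ_j.
\end{equation}
Divide $\R$ into intervals of length $\delta_j$. Call one of them \emph{low} if the mean of $\widetilde Q_j$ over it is at most $\delta_j^{7/4}$. Let $G_j^-$ and $G_j^+$ be the nearest low intervals lying to the left and to the right of $v$. They exist, because $q_w=0$ for $w\notin\I$, and they depend only on $j$, $R$ and $v$.

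\begin{lemma}\label{low}
For $m$-a.e. $(z,v)$ we have $\dist(v,G_j^\pm)\ge r_j^{o(1)}$ and, for all large $j$,
\begin{equation}\label{persist}
\frac1{\delta_j}\int_{G_j^\pm}Q_l(w)dw\le\delta_j^{3/2}Q_l(v)\quad\mbox{for all }l\ge j+i_0.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from (\ref{sand}), Lemma~\ref{iter} and the Lipschitz bound. For the second, fix $j$, $v$, $R$ and $G=G_j^\pm$. Let $\lambda$ be the mean over $w\in G$ of the measures $q_w|_{R^*}$. Its mass is at most $\delta_j^{7/4}|R|/r_j$. The kernels defining $Q_l$ are superpositions of indicators of the sets $E_r$. So by Lemma~\ref{cover}, the points of $R$ where (\ref{persist}) fails have $q_v$-measure at most $C\delta_j^{1/4}|R|/r_j$.

At a typical point, $\widetilde Q_j(v)\ge\delta_j^{1/8}$ for large $j$. For tiles with this property the last bound is at most $C\delta_j^{1/8}q_v(R^*)$. Sum over these tiles, integrate in $v$, and apply the Borel--Cantelli lemma.
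\end{proof}

\begin{lemma}\label{open}
For $m$-a.e. $(z,v)$ and large $j_0$, the interval $I_\infty=\bigcap_{j\ge j_0}I_j$ has positive length.
\end{lemma}

\begin{proof}
Take a typical point to which Lemmas~\ref{nodes} and~\ref{low} apply. Write $(\alpha_j,\beta_j)=\bigcap_{j_0\le i\le j}I_i$, and suppose that both $\alpha_j$ and $\beta_j$ tend to $v$. Call $j$ a \emph{left break} if $\alpha_j>\alpha_{j-1}+\delta_j$, and define right breaks symmetrically. We have $\sum_{i>j}\delta_i\le C_1\delta_j$, while $v-\alpha_j$ and $\beta_j-v$ are at least $r_j^{o(1)}$ by (\ref{far}). So there are infinitely many breaks of each kind.

A break produces an approximate double zero. Indeed, let $j$ be a large left break. Then $Q_j(\alpha_j)=\delta_j^2$, and (\ref{prof}) gives $|Q_j-p_j|\le C\delta_j^2$ on $[\alpha_j-\delta_j,v]\subset I_{j-1}$. Thus $p_j(\alpha_j)\le C\delta_j^2$ and $p_j(\alpha_j-\delta_j)\ge-C\delta_j^2$. Since the $p_j''$ are uniformly bounded, $p_j'(\alpha_j)\le C\delta_j$. Hence $Q_j\le C\delta_j^2$ on $[\alpha_j,\alpha_j+(C_1+3)\delta_j]$. By (\ref{sand}) it follows that
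$$
G_j^-\subset(\alpha_j+C_1\delta_j,v).
$$
In particular, $G_j^-\subset(\alpha_i,v)$ for all $i\ge j$ preceding the next left break. The same holds on the right.

Let $j<l$ be consecutive left breaks, and let $j'$ be the last right break before $l$. Then $j'\to\infty$ as $j\to\infty$. The three intervals $G_j^-$, $G_l^-$, $G_{j'}^+$ lie in $(\alpha_{l-1},\beta_{l-1})$. There $p=p_{l+i_0}$ differs from $Q_{l+i_0}$ by at most $C\delta_l^2$, and $p(v)\ge r_l^{o(1)}$. Let $G$ be one of the three intervals, and let $\delta\ge\delta_l$ be its length. By (\ref{persist}), the mean of $|p|$ over $G$ is at most $2\delta^{3/2}p(v)$. So we can choose a node in the first third of $G$ and a node in its last third at which
$$
|p|\le6\delta^{3/2}p(v).
$$

Suppose that $\dist(G_j^-,G_l^-)\ge\delta_j^{1/10}$. By the first claim of Lemma~\ref{low}, each of the three intervals $G$ is then at distance at least $\delta^{1/10}$ from the other two. Its nodes contribute at most $C\delta^{3/2-1-4/10}p(v)$ to the sum in Lemma~\ref{nodes}. We get
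$$
p(v)\le C\bigl(\delta_j^{1/10}+\delta_{j'}^{1/10}\bigr)p(v),
$$
which is impossible for large $j$.

Hence $\dist(G_j^-,G_l^-)<\delta_j^{1/10}$ for all large consecutive left breaks. Fix a large left break $j$. Summing a geometric series, we see that for every later left break $l$ the interval $G_l^-$ lies within $C\delta_j^{1/10}$ of $G_j^-$. This is less than $\frac12\dist(v,G_j^-)$. Since $G_l^-\subset(\alpha_l,v)$, the sequence $\alpha_l$ cannot tend to $v$, a contradiction.
\end{proof}

\begin{lemma}\label{dens}
For $\bar m$-a.e. $z$ we have $\limsup_{r\to0}r\bar q(z+E_r)/|E_r|>0$.
\end{lemma}

\begin{proof}
Let $Z_0$ be the set of points $(z,v)$ as in Lemma~\ref{open} for which the upper limit is zero. At such a point, $\langle u\in I_\infty\rangle_{z+E_r}\to0$ by Proposition~\ref{profile}. Apply Lemma~\ref{poinc} with a fixed interval $J\subset I_\infty$ and the scale $Cr$, where $C$ is so large that $E_r\subset E_{Cr,J}$. The right side tends to zero. For $w\in J$, the functions $\chi_w$ and $\chi_v$ agree outside $\{u\in I_\infty\}$. Therefore
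$$
\langle u>v\rangle_{z+2E_r}\,\langle u\le v\rangle_{z+2E_r}\to0.
$$
So for each $\delta>0$ and all small $r$, the function $f(\cdot,v)$ corresponding to $(r,\I)$ stays outside $(\delta,1-\delta)$ throughout $z+E_r$. Fubini's theorem, Fatou's lemma and (\ref{twosided}) give $m(Z_0)\le C\delta$. Hence $m(Z_0)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th3}}

Disintegrate $m=m_z(dv)\,\bar m(dz)$, with probability measures $m_z$. By Theorem~\ref{th2}, $\bar m$ is singular with respect to Lebesgue measure. So by Lemmas~\ref{cover}, \ref{typ} and~\ref{dens}, $\bar m$-a.e. $z$ has the following properties:
\begin{itemize}
\item $\int_{z+E_r}|g|^2=o(\bar m(z+E_r))$;
\item $z$ is a Lebesgue point of $z'\mapsto\int\psi\,dm_{z'}$, with respect to $\bar m$ and the sets $E_r$, for every continuous $\psi$;
\item property (c) of Lemma~\ref{typ} holds for $J=\I$ and all small $r_j$;
\item the upper limit in Lemma~\ref{dens} is positive.
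\end{itemize}
Fix such a point. Let $\mu_r$ be the image of $(r/\det T_r)\bar m$ under $z'\mapsto T_r^{-1}(z'-z)$.

\medskip
\emph{Blow-up limits.} By Corollary~\ref{reg} and (\ref{upper}), every sequence of dyadic scales tending to zero has a subsequence along which $u_r\to U$ in $L^1_{loc}(\R^N)$ and $\mu_r\rightharpoonup\mu$. Write $\chi_v$ now for $\one_{\{U>v\}}$. By the first two properties, (\ref{kin}) and (\ref{chain}) become
\begin{equation}\label{lim}
P\Phi'(v)\cdot\nabla\chi_v=\partial_v(\mu\otimes m_z),\qquad a(v)\nabla\chi_v=0.
\end{equation}
Suppose that $\mu\ne0$. The first equation shows that $m_z=H(v)dv$ with a Lipschitz function $H$.

Now pass to the limit in property (c) at the scales $2^ir$, with $i$ fixed. In rescaled variables, the integral of $re$ tends to zero by (\ref{upper}). The term $r\,a\nabla f\cdot\nabla f$ tends to zero in $L^1_{loc}$ by (\ref{lim}). The functions $r\hat q$ converge locally uniformly to the product of $H(v)$ and a convolution of $\mu$. For large $i$ this convolution is positive near the origin, and the support of the kernel contains any given ball. We conclude that
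$$
H(U)=0\quad\mbox{a.e. in }\R^N.
$$

Thus on each component of $\{H>0\}$ the function $\chi_v$ is a fixed indicator $\one_\Sigma$. By (\ref{lim}), $P'\nabla\one_\Sigma=0$, and $P\Phi'(v)\cdot\nabla\one_\Sigma=H'(v)\mu$ for a.e. $v$ in the component. These vectors $P\Phi'(v)$ span $\R\times K$, by (R) and (ND). Hence $\nabla\one_\Sigma=\zeta\mu$, where $\zeta\in\R\times K$ is determined by $H'=\zeta\cdot\Phi'$ on the component. It is nonzero, since $H$ is not constant there. With $\nn=\zeta/|\zeta|$ and $\vartheta=1/|\zeta|$, it follows that for some $\ell\in\R$
$$
\Sigma=\{\nn\cdot y>\ell\},\qquad\mu=\mu^\ell\doteq\vartheta\,\Hn|_{\{\nn\cdot y=\ell\}}.
$$
Different components give nested half-spaces with the same boundary, and hence the same $\Sigma$ and $\zeta$.

For a.e. $v$ with $H(v)=0$ we have $H'(v)=0$ and $\nn\cdot\Phi'(v)\ne0$. The set $\{U>v\}$ is then invariant in a direction transversal to $\partial\Sigma$. As it contains $\Sigma$ or is contained in $\Sigma$, it is of full or zero measure. So $U$ takes one value $u_+$ on $\Sigma$ and one value $u_-<u_+$ outside $\Sigma$. Moreover, $[u_-,u_+]$ is the support of $H$, and
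\begin{equation}\label{H}
H(v)=\vartheta^{-1}\nn\cdot(\Phi(v)-\Phi(u_-))\ \mbox{ on }[u_-,u_+],\qquad\nn\cdot[\Phi]=0.
\end{equation}
The quantities $u_\pm$, $\nn$, $\vartheta$ are determined by $m_z$. Only $\ell$ may depend on the subsequence.

\medskip
\emph{Uniqueness of the limit.} Some limit $\mu$ is nonzero, by Lemma~\ref{dens}. Doubling the scale turns $\mu^\ell$ into $\mu^{\ell/2}$, and the set of limits is closed. So $\mu^0$ is a limit. Put $F(\mu)=\int(1-|y|)^+d\mu$. The number $F(\mu^\ell)$ decreases strictly with $|\ell|$ as long as it is positive.

If there were a limit other than $\mu^0$, we could find $0<\gamma<F(\mu^0)$ and infinitely many $j$ with $F(\mu_{r_j})\ge\gamma>F(\mu_{r_{j-1}})$. In the limit this gives $F(\mu^\ell)\ge\gamma\ge F(\mu^{\ell/2})$ for some $\ell$, which is impossible. Hence $\mu_{r_j}\to\mu^0$, and $u_{r_j}$ converges to the jump with $\ell=0$. These limits are invariant under all the dilations, so the convergence holds as $r\to0$. Thus $z$ is a shock point.

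\medskip
\emph{Rectifiability.} By the theorems of Lusin and Egorov, $\bar m$ is concentrated on countably many disjoint compact sets $S_i$ of such points, on each of which $\nn$ and $\vartheta$ are continuous and $\mu_r$ converges uniformly. Let $z,z'\in S_i$ and $z'-z\in\partial E_r$. For fixed $\epsilon>0$ and small $r$ we have $\bar m(z'+E_{\epsilon r})\ge c_\epsilon|E_r|/r$. So $T_r^{-1}(z'-z)$ must approach the support of the limit measure at $z$. This means that
$$
|\nn(z)\cdot(z'-z)|=o(r)\quad\mbox{uniformly on }S_i.
$$
Note also that $r\le|z'-z|$.

After subdividing $S_i$, we may assume that $\nn$ is close to a fixed unit vector $\nn_0\in\R\times K$, and that $|\nn_0\cdot(z'-z)|\le r/2$ for all such pairs. Let $\pr$ be the orthogonal projection along $\nn_0$; it commutes with $T_r$. Then $\pr(z'-z)\notin\frac12E_r$. So $S_i$ lies on a Lipschitz graph, with normal $\nn$ at $\Hn$-a.e. point of $S_i$. Moreover, the part of $S_i$ above $\pr(z+E_r)$ lies in $z+E_{4r}$.

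Let $S_i'$ be the set of $\bar m$-density points of $S_i$ lying in $S_i$. At these points $\bar m|_{S_i}$ has the same blow-up as $\bar m$. Its projection therefore has density $\vartheta/|\nn\cdot\nn_0|$ with respect to Lebesgue measure, computed along the sets $\pr(z+E_r)$. The differentiation theorem of Lemma~\ref{cover}, used in the hyperplane, and the area formula give
$$
\bar m|_{S_i}=\vartheta\,\Hn|_{S_i'}.
$$
Put $S=\bigcup_iS_i'$, exhausting $\Omega$ by sets $\Omega_0$. By (\ref{H}) and an integration by parts,
$$
\mu_\eta=-\Bigl(\int_{u_-}^{u_+}\eta''(v)\,\nn\cdot(\Phi(v)-\Phi(u_-))dv\Bigr)\Hn|_S=\nn\cdot([\eta],[\varphi_\eta])\,\Hn|_S.
$$
This is (\ref{jump}). \qed

\subsection{Proof of Theorem~\ref{th4}}\label{last}

Over the set of continuity points, $m$ is carried by the graph $v=u(z)$. Since $m\le q_v\,dv$, it gives no mass to a null set of levels. So only continuity points with $u(z)$ in one of the components $O$ matter. Near such a point, $u$ has compact range in $O$. If (ND) holds on $O$, Theorem~\ref{th3} applies, and a continuity point is not a shock point.

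Otherwise, let $K_0$ be the space of $\xi\in K$ for which $\xi\cdot\varphi$ is affine on $O$. After a Galilean change of variables, these functions are constant. Write $x=(x',x'')$ with $x''\in K_0$ and $x'\perp K_0$. Then Definition~\ref{def} involves no derivatives in $x''$. By Fubini's theorem, applied to countable dense families of entropies and test functions, $u(\cdot,\cdot,x'')$ is an e.s. in the variables $(t,x')$ for a.e. $x''$. The measure $m$ is the integral of the corresponding measures with respect to $dx''$. The reduced equation satisfies (R) and (ND) and has at most four inviscid directions. For a.e. $x''$, every continuity point of $u$ in the slice is a continuity point of $u(\cdot,\cdot,x'')$. Theorem~\ref{th3}, applied in each slice, completes the proof. \qed

\end{document}
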